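\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bM}{\mathbf M}
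\newcommand{\one}{\mathbf 1}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title[Moments over prime values of polynomials]{Moments of Quadratic $L$--functions over the Prime Values of Polynomials for the Rational Function Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M38 (Primary), 11M50, 11N32, 14F20 (Secondary)}
\keywords{function fields, moments of quadratic Dirichlet $L$--functions, prime polynomials, Bateman--Horn conjecture, nearby cycles}

\begin{abstract}
Let $F_1,\dots,F_r$ be polynomials over $\fq[T]$ whose product is separable. We obtain asymptotic formulae, with a power saving, for all joint moments of the central values $L(\frac12,\chi_{F_j(A)})$, where $A$ runs over the monic polynomials of large degree for which the $F_j(A)$ are primes of odd degree. The field $\fq$ is fixed, with $q$ odd and large in terms of the order of the moment and the degrees of the $F_j$. It may be a prime field. The families covered include the primes, the twin primes, prime tuples of any length, and sparse sets such as the primes $A^3+T$. The same formulae are proved for square--free values. The main ingredient is a cohomological vanishing theorem in characteristic $p$ which allows wild ramification.
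\end{abstract}

\maketitle

\section{Introduction}

Keating and Snaith \cite{KS} conjectured that the moments of quadratic Dirichlet $L$--functions over fundamental discriminants satisfy
\begin{equation}
\sideset{}{^*}\sum_{0<d\le X}L(\tfrac12,\chi_d)^k\sim C_kX(\log X)^{k(k+1)/2},
\end{equation}
and the recipe of \cite{CFKRS} predicts the lower order terms. The conjecture is known for $k=1,2$ by Jutila \cite{J}, for $k=3$ by Soundararajan \cite{S}, and for $k=4$ by Shen and Stucky \cite{ShS}.

Much less is known when $d$ is confined to a sparse set. Goldfeld and Viola \cite{GV} raised the question for primes, and Jutila \cite{J} found the first moment. The second moment was evaluated by Baluyot and Pratt \cite{BP} under the Generalized Riemann Hypothesis, and unconditionally by Li \cite{Li}. Over $\fq(T)$ with $q$ fixed, Andrade and Keating \cite{AK} obtained the first two moments over primes and posed the problem of the higher ones. Bui and Florea \cite{BF} refined the second moment, and Andrade, Jung and Shamesaldeen \cite{AJS} conjectured formulae for all moments.

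For the family of \emph{all} square--free polynomials of odd degree, the $k$th moment is now known when $q$ is large in terms of $k$. This is due to Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. Random matrix theory predicts more: arithmetic constraints on the conductor should affect the moments only through an Euler product. This suggests the following problem.

\begin{problem}\label{prob}
Given polynomials $F_1,\dots,F_r$ and integers $k_j\ge0$, find an asymptotic formula for
\[
\sum_{A}\ \prod_{j=1}^rL(\tfrac12,\chi_{F_j(A)})^{k_j},
\]
where $A$ runs over the arguments of a given size at which every $F_j(A)$ is prime.
\end{problem}

The case $r=1$, $F_1(A)=A$ is the problem of Andrade and Keating. The case $k_1=\dots=k_r=0$ is the Bateman--Horn conjecture. Entin \cite{E} treated the latter as $q\to\infty$. For fixed $q$, a sufficiently high power of an odd prime, Sawin and Shusterman settled it for twin primes \cite{SS1} and for quadratic polynomials \cite{SS2}. In this paper we solve Problem \ref{prob} over $\fq[T]$, for conductors of odd degree, when $q$ is fixed, odd, and large in terms of the $k_j$ and the degrees of the $F_j$. As in \cite{MPPR}, we do not obtain a single $q$ that works for all moments.

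We expand the product of $L$--functions in irreducible characters, following Sawin \cite{Sa1} and \cite{BDPW}, and we detect primes by exterior powers of the permutation representation, as in \cite{Sa2,ES,Ma}. The small characters give the main term. The large ones must be shown to have no cohomology in low degrees. Two things prevent an appeal to the known results on braid groups. The parameter space is no longer a configuration space, and its boundary may be wildly ramified where $p$ roots of $A$ collide, so the usual comparison with characteristic zero is unavailable.

We overcome this by passing to nearby cycles at infinity, where only a few roots can take part in collisions of order three or more. We separate those roots from the rest without computing their contribution. What remains is a tame problem on the space of cube--free polynomials, which we solve over $\C$. The idea of controlling higher homology by the algebra formed by the $H_0$'s goes back to Ellenberg, Venkatesh and Westerland \cite{EVW}, and is developed in \cite{MPPR,ES}. Vanishing cycles were applied to sums over polynomials in \cite{Sa2,SS2}.

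\section{Statement of Results}

\subsection{Quadratic Dirichlet $L$--functions}
Let $q$ be odd. We write $\cM_n$ for the set of monic polynomials of degree $n$ in $\fq[T]$, and $|f|=q^{\deg f}$. The letter $Q$ denotes a prime, that is, a monic irreducible polynomial. If $D\in\cM_{2g+1}$ is square--free, then by Weil's theorem
\begin{equation}
L(s,\chi_D)=\sum_{f\ \mathrm{monic}}\leg Df|f|^{-s}=\det(1-x\Theta_D),\qquad x=q^{1/2-s},
\end{equation}
where $\Theta_D\in\mathrm{USp}(2g)$ is the normalized Frobenius class of the hyperelliptic curve defined by $D$. Put
\begin{equation}
\Lambda_D(x)=x^{-g}\det(1-x\Theta_D),\qquad \omega_D(y)=\frac1{1-y}\prod_{Q\mid D}(1-y^{\deg Q}).
\end{equation}
Then $\Lambda_D(1)=L(\frac12,\chi_D)$ and $\omega_D(0)=1$, while $\omega_D(1)$ equals $\deg D$ if $D$ is prime and $0$ otherwise.

\subsection{Polynomial Families}
Fix $F_1,\dots,F_r\in\fq[T][Y]$, where $F_j$ has degree $\nu_j\ge1$ in $Y$ and monic leading coefficient $f_j\in\fq[T]$. We assume that $F=F_1\cdots F_r$ is separable over $\fq(T)$, and put $\nu=\sum\nu_j$. Throughout, $n$ is a large integer for which all the degrees
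\[
\deg F_j(A)=\nu_jn+\deg f_j=2g_j+1\qquad(A\in\cM_n)
\]
are odd. Let $U$ be the variety of monic $A$ of degree $n$ such that every $F_j(A)$ is square--free.

Fix integers $0\le k_j\le k$, and variables $\bx=(x_{ji})_{j\le r,\,i\le k_j}$ and $\by=(y_j)_{j\le r}$. For a prime $Q$ of degree $e$ let
\begin{equation}
E_Q=\frac1{|Q|^2}\sum_{\substack{a\bmod Q^2\\ Q^2\nmid F_j(a)\ \forall j}}\ \prod_{j=1}^r\left(1-\one_{Q\mid F_j(a)}\,y_j^e\right)\prod_{i=1}^{k_j}\left(1-\leg{F_j(a)}Q\frac{x_{ji}^e}{|Q|^{1/2}}\right)^{-1},
\end{equation}
and define
\begin{equation}
\Delta(\bx)=\prod_j\prod_{i\le i'}(1-x_{ji}x_{ji'}),\qquad \cA(\bx,\by)=\frac{\Delta(\bx)}{\prod_j(1-y_j)}\prod_QE_Q.
\end{equation}
By Lemma \ref{euler} the power series $\cA$ converges for $|x_{ji}|,|y_j|\le q^{1/8}$. The recipe of \cite{CFKRS} predicts the main term $q^n\cW\cA$, where
\begin{equation}
\cW G(\bx,\by)=\sum_{\epsilon_{ji}=\pm1}\frac{G(\bx^\epsilon,\by)}{\Delta(\bx^\epsilon)}\prod_{j,i}x_{ji}^{-\epsilon_{ji}g_j},\qquad \bx^\epsilon=(x_{ji}^{\epsilon_{ji}}).
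\end{equation}
The poles of the individual terms cancel in the sum.

\subsection{The Main Results}

\begin{thm}\label{thm1}
There are $q_0$ and $\delta>0$, depending only on $k$ and $\nu$, such that for every odd $q\ge q_0$,
\begin{equation}
\sum_{A\in U(\fq)}\ \prod_{j=1}^r\omega_{F_j(A)}(y_j)\prod_{i=1}^{k_j}\Lambda_{F_j(A)}(x_{ji})=q^n\,\cW\cA(\bx,\by)+O\big(q^{(1-\delta)n}\big),
\end{equation}
uniformly for $|x_{ji}|=1$ and $|y_j|\le1$. The implied constant depends on $q$, $k$ and the $F_j$.
\end{thm}

Taking $y_j=0$ asks that $F_j(A)$ be square--free, and taking $y_j=1$ asks that it be prime. In particular we obtain the answer to Problem \ref{prob}. Put $c_k=\prod_{i=1}^k i!/(2i)!$ and $K=\sum_jk_j(k_j+1)/2$.

\begin{thm}\label{thm2}
For odd $q\ge q_0$ there is a polynomial $\mathcal R$ of degree at most $K$ such that
\begin{equation}
\sum_{\substack{A\in\cM_n\\ F_1(A),\dots,F_r(A)\ \mathrm{prime}}}\ \prod_{j=1}^r(2g_j+1)L(\tfrac12,\chi_{F_j(A)})^{k_j}=q^n\mathcal R(n)+O\big(q^{(1-\delta)n}\big).
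\end{equation}
The coefficient of $n^K$ in $\mathcal R$ is $\cA(\one,\one)\prod_jc_{k_j}\nu_j^{k_j(k_j+1)/2}$.
\end{thm}

Remark \ref{nonzero} says exactly when this coefficient is non--zero. It is non--zero, for example, for the primes $TA^2+1$, and for the primes $A^\nu+T$ with $\nu$ odd and prime to $q$. For prime tuples the result is as follows.

\begin{cor}
Let $h_1,\dots,h_r\in\fq[T]$ be distinct, with $q$ odd and large in terms of $k$ and $r$. As $n\to\infty$ through odd integers,
\begin{equation}
\sum_{\substack{A\in\cM_n\\ A+h_1,\dots,A+h_r\ \mathrm{prime}}}\ \prod_{j=1}^rL(\tfrac12,\chi_{A+h_j})^{k_j}\sim\mathfrak a\,c_{k_1}\cdots c_{k_r}\,q^nn^{K-r},
\end{equation}
where
\[
\mathfrak a=\prod_Q\Big(1-\frac1{|Q|}\Big)^{K-r}\frac1{|Q|}\sum_{\substack{a\bmod Q\\ Q\nmid a+h_j\ \forall j}}\ \prod_j\left(1-\leg{a+h_j}Q|Q|^{-1/2}\right)^{-k_j}>0.
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm2} with $F_j=Y+h_j$. The identity $1-u=\prod_Q(1-u^{\deg Q}/|Q|)$ turns $\cA$ into a single Euler product. By \eqref{EQ}, in which now $\rho_j=1$ and $a_j=0$, this product converges absolutely at $(\one,\one)$, where it equals $\mathfrak a$. Every factor is positive once $q>r$.
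\end{proof}

Thus, apart from an Euler product, the central values at the members of a prime tuple have the moments of independent symplectic characteristic polynomials. For $r=1$ we obtain the formulae predicted in \cite{AJS}, for large $q$. When $r=1$ and $k_1=2$ the constant is $\frac1{24}(1-q^{-1})$, in agreement with \cite{AK}.

\section{Cube--free Polynomials}

In this section we work over $\C$. The coefficient field for all sheaves in the paper is $\overline{\mathbb Q}_\ell\cong\C$, with $\ell\nmid q$.

\subsection{Preparation}\label{prep}
Let $\Br_m$ be the braid group and $\mathsf P_m$ its permutation representation. Let $\mathsf B_m$ be the unreduced Burau representation at $-1$, in which each generator acts on two adjacent basis vectors by $\left(\begin{smallmatrix}2&-1\\1&0\end{smallmatrix}\right)$. For odd $m$ it is the sum of the trivial representation and the $H^1$ of the hyperelliptic curve branched at the $m$ points and $\infty$. Put
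\[
\mathsf E_m={\textstyle\bigwedge^*}(\mathsf B_m^{\oplus k}\oplus\mathsf P_m),
\]
and call a representation \emph{special} if it is a direct summand of a sum of copies of $\mathsf E_m$. The restriction of $\mathsf E_m$ to $\prod\Br_{m_i}$, where $m=\sum m_i$, is $\boxtimes_i\mathsf E_{m_i}$. An exterior product of indecomposable representations is indecomposable. So, by the Krull--Schmidt theorem, any summand of a sum of copies of $\boxtimes_i\mathsf E_{m_i}$ is a direct sum of exterior products of special representations.

Let $\cC_m\subset\C^m$ be the space of monic polynomials $W$ of degree $m$ with no root of multiplicity three or more. Fix distinct real numbers $\alpha_1,\dots,\alpha_v$ and a special representation $M$ of $\Br_{vm}$. Pull $M$ back along
\[
(W,t)\longmapsto\prod_{i=1}^v(W-t\alpha_i),
\]
on the set where this product is square--free. Let $\cS(M)$ be the sheaf on $\cC_m$ whose stalk at $W$ is the space of sections of the pull--back over the pairs $(W',t)$ with $W'$ near $W$ and $t>0$ small.

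On square--free polynomials $\cS(M)$ is a local system. Near a double root of $W$, with critical value $c$, the pull--back is singular along $v$ divisors $c+t\beta_i=0$ with distinct $\beta_i$. The stalk consists of the vectors fixed by the loops around these divisors. This picture is topologically constant in families. Hence the sheaf does not change if we replace the $\alpha_i$ by holomorphic functions with distinct values on a simply connected domain containing the roots of $W$, and keep only the $vm$ nearby zeros. The functions may depend on a parameter in a contractible space.

For a tuple $\bM=(M_j)$ of special representations of the groups $\Br_{\nu_jm}$, put $\cS(\bM)=\bigotimes_j\cS(M_j)$. Let $\overline\cS(\bM)$ be its underived direct image on $\C^m$. Suppose the roots lie in disjoint simply connected domains, with $m_i$ of them in the $i$th, and write $W=\prod W_i$ accordingly. On the $i$th domain $W-t\alpha$ is a unit times $W_i-t\alpha W_i/W$. So on this open set
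\begin{equation}\label{factor}
\overline\cS(\bM)\cong\bigoplus\ \boxtimes_i\ \overline\cS(\bM^{(i)}),
\end{equation}
where $M^{(i)}_j$ is special and is a summand of the restriction of $M_j$ to $\Br_{\nu_jm_i}$.

Let $\Gamma_2\subset\Br_{2v}$ be the image of $\pi_1(\C\setminus\{-\alpha_i\})$ under $c\mapsto\prod_i(T^2-c-\alpha_i)$, with a large positive base point. Divide $vm$ real points into $m$ consecutive blocks of size $v$. Let $\Gamma_m\subset\Br_{vm}$ be generated by the $m-1$ copies of $\Gamma_2$ on adjacent blocks, and let $\Gamma_m$ be trivial for $m\le1$. The loop at infinity in $\Gamma_2$ is the monodromy of exchanging two adjacent roots of $W$. Therefore
\begin{equation}\label{H0}
H^0(\cC_m,\cS(\bM))=\bigotimes_jM_j^{\Gamma_m},
\end{equation}
where $v=\nu_j$ in the $j$th factor. The aim of this section is to extend this to higher degrees.

\begin{prop}\label{top}
There is an integer $\kappa=\kappa(k,\nu)$ with the following property. If $H^d(\cC_m,\cS(\bM))\ne0$, then every $M_j$ has a non--zero vector fixed by $\Gamma_{m-\kappa d}$.
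\end{prop}

\subsection{Secondary Lemmas}
Let $R_m=\bigotimes_j(\mathsf E_{\nu_jm}^{\Gamma_m})^\vee$. Since $\mathsf E_{vm}=\mathsf E_v^{\otimes m}$, concatenation makes $R=\bigoplus R_m$ a graded algebra generated by $R_1$.

\begin{lem}\label{rate}
There is an integer $\kappa_0\ge1$ such that $\Tor^R_u(\C,\C)$ lies in degrees at most $\kappa_0u$, for all $u$.
\end{lem}

\begin{proof}
Consider one index $j$, and put $v=\nu_j$ and $N=(\mathsf B_v^{\oplus k}\oplus\mathsf P_v)^\vee$. As $c$ goes round a large circle, the two blocks $\pm\sqrt{c+\alpha_i}$ change places and each makes the same half turn. By the Burau matrices, this element of $\Gamma_2$ acts on $N\oplus N$ by a block matrix with one diagonal block zero. Its off--diagonal blocks $\theta,\theta'$ agree up to sign on each summand of $N$, so they commute. For homogeneous $a,b\in\bigwedge^*N$ we obtain, up to exchanging left and right, a relation
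\[
ab=\pm\theta(b)\theta'(a)+\sum a'b',\qquad \deg a'>\deg b,\quad\deg a'+\deg b'=\deg a+\deg b.
\]
If $\deg a\le\deg b$, the terms $a'b'$ have a larger sum of squared degrees than $ab$.

Choose a homogeneous basis $(e_h)$ of $\bigwedge^*N$ such that $\theta$ and $\theta'$ send $e_h$ to a non--zero multiple of $e_h$ plus later vectors. Give $e_h$ the weight $L(\deg e_h)^2+h$, with $L$ large. Then any two basis vectors commute up to a non--zero scalar, modulo products of larger weight. Tensoring over $j$ and adding weights, we get a basis of $R_1$ with the same property.

Filter $R$ by the exponent vectors of words in this basis, ordered by weight and then lexicographically. The associated graded algebra is a skew polynomial ring modulo a monomial ideal, and its $\Tor$ groups bound those of $R$. Rescaling basis vectors identifies its bar complex with that of the corresponding commutative monomial ring. For a finitely generated commutative graded algebra the assertion is Backelin's theorem that the rate is finite \cite{Ba,ERT}.
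\end{proof}

\begin{lem}\label{costalk}
Let $m\ge3$, and let $\iota$ be the inclusion of $\{(T-z)^m:z\in\C\}$ in $\C^m$. If $\cH^b\iota^!\overline\cS(\bM)\neq0$, then $b\ge2$ and $m\le2\kappa_0b$.
\end{lem}

\begin{proof}
We have $b\ge2$ because $\overline\cS(\bM)$ is a direct image from $\cC_m$. For the other bound we may assume $M_j=\mathsf E_{\nu_jm}$. We use the Fox--Neuwirth cells (compare \cite{ETW}). The polynomials with real roots are divided into open cells indexed by the compositions $(a_1,\dots,a_u)$ of $m$. Such a cell has dimension $u$, and by \eqref{factor} and \eqref{H0} the stalk on it is $R_{a_1}^\vee\otimes\dots\otimes R_{a_u}^\vee$. The maps between stalks are the natural inclusions. So the compactly supported cochain complex is dual to the degree $m$ part of the reduced bar complex of $R$, and has no cohomology below degree $m/\kappa_0$.

Now map $\C^m$ to the space of multisets of imaginary parts of the roots. The fibres are products of spaces of the kind just considered. By \eqref{factor} we get $H^i_c(\C^m,\overline\cS(\bM))=0$ for $i<m/\kappa_0$. The sheaf is invariant under translation and positive scaling of the roots, so the stalk of $\cH^b\iota^!\overline\cS(\bM)$ is $H_c^{b+2}(\C^m,\overline\cS(\bM))$. Thus $m\le\kappa_0(b+2)\le2\kappa_0b$.
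\end{proof}

Let $V$ be the $H^1$ of a hyperelliptic curve of genus $g$, and $\mathsf P$ the permutation representation on its $2g+2$ branch points. Let $V_\lambda$ be the irreducible representation of $\Sp(V)$ with highest weight $\lambda$.

\begin{lem}\label{inv}
Let $\Br_{vm}$ act by moving $vm$ of the branch points inside a disc. If $\lambda_1\le k$ and $(V_\lambda\otimes\bigwedge^i\mathsf P)^{\Gamma_m}\ne0$, then
\[
|\lambda|+i\le(k+1)\big(2g+2-v(m-2)\big).
\]
\end{lem}

\begin{proof}
This is trivial for $m\le2$. Lowering $m$ by one if necessary, it suffices to prove the bound with $m-1$ in place of $m-2$, for odd $m\geq3$.

Taking $c$ in the upper half plane, we see that $\Gamma_2$ is generated by the half twists along the $v$ segments joining $\pm\sqrt{c+\alpha_i}$. Any two of these cross once, so their vanishing cycles have intersection number $\pm2$. Thus $\Gamma_m$ is generated by half twists along $v(m-1)$ arcs, forming $v$ paths with disjoint sets of $m$ vertices, and the intersection graph of the vanishing cycles is connected. Modulo $2$ the intersection number counts common end points. As $m-1$ is even, the Gram determinant is odd, and the cycles span a non--degenerate subspace $V'$ of dimension $v(m-1)$.

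By \cite[Lemme 5.11]{D1} the image of $\Gamma_m$ is Zariski dense in $\Sp(V')$. That group is connected, so the closure of the image acting on $V\oplus\mathsf P$ is $\Sp(V')\times S_m^v$. By the branching rule, $V_\lambda$ has an $\Sp(V')$--invariant only if $\lambda$ has at most $2g-v(m-1)$ rows. Also $\bigwedge^a\mathsf P_m$ has invariants only for $a\le1$, which forces $i\le2g+2-v(m-1)$.
\end{proof}

\subsection{Proof of Proposition \ref{top}}
Take $\kappa=4\kappa_0$ and use induction on $d$. The case $d=0$ is \eqref{H0}. Let $d\ge1$. By scaling, $H^d(\C^m,\overline\cS(\bM))=0$. So $H^d(\cC_m,\cS(\bM))$ embeds in the local cohomology of degree $d+1$ along $\C^m\setminus\cC_m$.

Stratify this closed set by the list of those multiplicities which are at least three. For some stratum $\iota:Y\to\C^m$ and some $b$ we have $H^{d+1-b}(Y,\mathcal F)\ne0$, where $\mathcal F=\cH^b\iota^!\overline\cS(\bM)$. Let $m_1$ be the sum of the listed multiplicities. By \eqref{factor} and Lemma \ref{costalk},
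\[
b\ge2,\qquad m_1\le2\kappa_0b\le\kappa(b-1).
\]
Recording the set $Z$ of roots of multiplicity at least three, with their multiplicities, makes $Y$ a fibre bundle. The fibre is the space of cube--free polynomials of degree $m-m_1$ with no root in $Z$. By the Leray spectral sequence, $\mathcal F$ has non--zero cohomology on a fibre in some degree at most $d+1-b$.

Draw disjoint rays from the points of $Z$ to infinity, with simply connected complement $\Omega$. Stratify the fibre by the sequences of multiplicities of the roots on the rays. A stratum with $m_2$ roots on the rays, counted with multiplicity, is the product of a cell and the space of cube--free polynomials with $m'=m-m_1-m_2$ roots in $\Omega$. Each distinct root on a ray imposes a nowhere dense condition in its own factor of \eqref{factor}, and no section of that factor has nowhere dense support. There are at least $m_2/2$ such roots. So the local cohomology sheaves of $\mathcal F$ along the stratum lie in degrees at least $m_2/2$.

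Without changing cohomology, we may fix a point of the cell and shrink $\Omega$ to a disc away from the rays. By \eqref{factor} the local cohomology sheaves then become sums of sheaves $\cS(\bM')$, where $M'_j$ is a special summand of the restriction of $M_j$ to $\Br_{\nu_jm'}$. Hence $H^{d'}(\cC_{m'},\cS(\bM'))\ne0$ for some such $\bM'$ and some
\[
d'\le d-(b-1)-m_2/2<d.
\]
By induction $M_j'$ has a non--zero vector fixed by $\Gamma_{m'-\kappa d'}$. Since $m_1+m_2\le\kappa(d-d')$, we have $m'-\kappa d'\ge m-\kappa d$. \qed

\section{The Vanishing Theorem}

We now work over $\Fb$. Regard $V$ and $\mathsf P$ as lisse sheaves on the space of square--free binary forms of even degree. A polynomial of degree $2g+1$ is a form of degree $2g+2$ with a root at $\infty$. Given partitions $\lambda_j$ with at most $g_j$ rows and $k$ columns, and integers $i_j\geq0$, put
\begin{equation}
\cL=\bigotimes_{j=1}^rF_j^*\big(V_{\lambda_j}\otimes{\textstyle\bigwedge^{i_j}}\mathsf P\big).
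\end{equation}

\begin{thm}\label{van}
There are constants $c_0=c_0(k,\nu)$ and $d_0=d_0(F_1,\dots,F_r)$ with the following property. If $d_0\le d\le n/c_0$ and $|\lambda_j|+i_j>c_0d$ for some $j$, then $H^e(U_{\Fb},\cL)=0$ for all $e\le d$.
\end{thm}

\subsection{Secondary Lemmas}
The phrase ``near a point'' refers to the strict henselization there. A complex is \emph{$d$--acyclic} at a point if its stalk has no cohomology in degrees at most $d$. It has \emph{depth} at least $n$ if it lies in ${}^pD^{\ge n}$. We use the following standard facts \cite{BBD}. For an immersion $\iota$, the functors $\iota^!$ and $R\iota_*$ preserve lower bounds for the depth, and restriction to a hypersurface lowers the depth by at most one. Moreover:
\begin{itemize}
\item[(D1)] Let $\cG$ have depth at least $n$, and let $\jmath$ be the complement of a closed set of dimension at most $n-d-2$. Then $\cG\to R\jmath_*\jmath^*\cG$ is an isomorphism on cohomology sheaves of degree at most $d$.
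\item[(D2)] A complex of depth at least $d+1$ on a vector space which is $d$--acyclic away from $0$ is $d$--acyclic at $0$.
\end{itemize}

Let $\cO$ be the ring of Witt vectors of $\Fb$, embedded in $\C$. Consider a scheme smooth over a space of monic polynomials, or of non--zero binary forms, over $\cO$. Call a sheaf on it \emph{stratified} if, after the roots are ordered, it is lisse on each stratum defined by their coincidences.

\begin{lem}\label{comp}
Let $\jmath$ be the inclusion of an open union of strata, and let $\mathcal F$ be a stratified sheaf on that open set. Then the sheaves $R^i\jmath_*\mathcal F$ are stratified, and their formation commutes with restriction to the fibres over $\Fb$ and $\C$.
\end{lem}

\begin{proof}
Order the roots and blow up the diagonals as in \cite{FM}. The strata pull back to unions of strata of a relative normal crossings divisor. Lisse sheaves on these are tame by Abhyankar's lemma, as the generic characteristic is zero. The assertion therefore holds on the blow--up, by the local description of tame sheaves \cite[XIII, \S2.1]{SGA7}. It descends by proper base change, since $\mathcal F$ is a summand of the derived direct image of its pull--back.
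\end{proof}

So the stalk of $R\jmath_*\mathcal F$ at an $\Fb$--point can be computed at a complex point which lifts it within its stratum. Applying this to $\mathcal Hom$, we see that lisse sheaves on the square--free locus which are isomorphic around the complex point are isomorphic near the $\Fb$--point.

The representation $\mathsf B_m$ is a lisse sheaf on square--free monic polynomials $W$ over $\cO$. For odd $m$ it is $V\oplus\one$. For even $m$ it is the tame specialization at $s=0$ of the pull--back of $V$ by $(1-sT)W$. The complex fundamental group surjects onto the fundamental group over $\cO$, so every special representation is such a lisse sheaf.

\begin{lem}\label{split}
Let $D$ be a non--zero binary form of even degree with a root of odd multiplicity, and let $\lambda_1\le k$. Near $D$, the sheaf $V_\lambda\otimes\bigwedge^i\mathsf P$ is a direct sum of sheaves $\bigotimes_zW_z^*M_z$. Here $z$ runs over the roots of $D$, the map $W_z$ gives the monic local factor at $z$, and $M_z$ is special.
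\end{lem}

\begin{proof}
By Lemma \ref{comp} we may work over $\C$, where the local fundamental group is $\prod_z\Br_{m_z}$. A circle round the root of odd multiplicity cuts the sphere into two discs, each with an odd number of branch points, and it lifts to a separating curve. Hence $V\oplus\one^{\oplus 2}\cong\bigoplus_z\mathsf B_{m_z}$. Also $\mathsf P=\bigoplus_z\mathsf P_{m_z}$. Since $V_\lambda$ is a summand of $(\bigwedge^*V)^{\otimes k}$, our representation is a summand of $\boxtimes_z\mathsf E_{m_z}$. Now use the Krull--Schmidt theorem as in \S\ref{prep}.
\end{proof}

\subsection{Preparation for the Proof}
Let $X$ be the vector space of polynomials $A$ of degree at most $n$, and let $t$ be the coefficient of $T^n$. We identify $X_0=\{t=0\}$ with the $n$--dimensional space of binary forms of degree $n-1$. Put
\[
D_j(A)=t^{\nu_j}F_j(A/t),
\]
a form of degree $2g_j+2$ which equals $f_jA^{\nu_j}$ on $X_0$. Replacing $F_j$ by $D_j$ extends $\cL$ to the open set $\mathbb G_m\times U\subset X$.

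For a lisse sheaf on the complement of a hypersurface, write $\Psi(\cdot)$ for the nearby cycles, with respect to $t$, of its derived direct image. This is a complex on $X_0$, and $\Psi(\cdot)[n]$ is perverse \cite[\S4]{I}. Let $S\subset\PP^1$ consist of $\infty$, the zeros of the $f_j$, and the zeros of the discriminant of $F$.

Near a non--zero $A\in X_0$, let $W_{z,j}$ be the local factor of $D_j$ at $z\in\PP^1$. We write $\cL_z$ for any sheaf $\bigotimes_jW_{z,j}^*M_j$ with the $M_j$ special, and $\cL_B=\bigotimes_{z\in B}\cL_z$. Suppose that $A$ has a simple root outside $S$. Then each $D_j$ has a root of odd multiplicity, namely that root if $\nu_j$ is odd, and $\infty$ if $\nu_j$ is even. So Lemma \ref{split} gives
\begin{equation}\label{Lsplit}
\cL\cong\bigoplus\bigotimes_z\cL_z\qquad\text{near }A.
\end{equation}

The first of the next two lemmas describes the tame part of the problem.

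\begin{lem}\label{tame}
Let $z\notin S$ be a root of $A$ of multiplicity $m$, and let $W$ be the local factor of $A$ at $z$. Near $A$, on the set where $W$ is cube--free,
\[
\cH^0\Psi(\cL_z)\cong W^*\cS,
\]
where $\cS$ is the reduction of a stratified sheaf over $\cO$ with complex fibre $\cS(\bM)$. If $m=1$, then $\cL_z$ is constant on the geometric generic fibre of $t$ near $A$. If $m=2$, the only other cohomology sheaf of $\Psi(\cL_z)$ is $\cH^1$, and it is a lisse sheaf on the divisor where $W$ has a double root.
\end{lem}

\begin{proof}
Lift the $F_j$ to $\cO$. Near $z$, the polynomial $F$ is a unit times $\prod_{i=1}^\nu(Y-\alpha_i(T))$, and the differences $\alpha_i-\alpha_{i'}$ are units. So, off $t=0$, the sheaf $\cL_z$ is singular only where some $A-t\alpha_i$ has a multiple root.

Around a point where $W$ is square--free, $\cL_z$ is therefore lisse off the smooth divisor $t=0$. It is tame by Abhyankar's lemma. Its nearby cycles form a lisse sheaf over $\cO$, compatibly with base change. This also proves the assertion for $m=1$.

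Around a point where $W$ has one double root, with critical value $c$, the sheaf is lisse off $t\prod_i(c+t\beta_i)=0$, and the $\beta_i-\beta_{i'}$ are units. Blowing up $t=c=0$ gives a relative normal crossings divisor, so we have tameness again. In both characteristics the nearby cycles along $c=0$ are then lisse, and are given by the cohomology of the affine line with the points $-\beta_i$ removed. The loop round each of these points acts on only one $M_j$. So the invariants are the tensor product of the invariants described in \S\ref{prep}.

By (D1), $\cH^0\Psi(\cL_z)$ is the direct image of its restriction to the locus with at most one double root. By Lemma \ref{comp} it is thus the reduction of a stratified sheaf, and by \S\ref{prep} the complex fibre of that sheaf is locally $W^*\cS(\bM)$. The same construction on monic polynomials, with constants $\alpha_i\in\cO$ distinct modulo $p$, defines $\cS$. Lemma \ref{comp} identifies the two sheaves near $A$.
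\end{proof}

The second lemma separates groups of roots from one another, with no tameness assumption. For a finite set $B\subset\PP^1$, let $l(B)$ be the total multiplicity on $B$ of $D_1(A)\cdots D_r(A)$. It is at most $\nu$ times the total multiplicity of $A$ on $B$, plus a constant depending on the $F_j$.

\begin{lem}\label{sep}
Suppose $l(B)\le n$. Near $A$ there is a smooth map $\pi_B:X\to X_B$ through which $t$ and all the $W_{z,j}$ with $z\in B$ factor. The kernel of $d\pi_B$ at $A$ consists of the forms in $X_0$ divisible by $\prod_{z\in B}\prod_jW_{z,j}$. On $X_0$, the part of $\dv A$ near $B$ also factors through $\pi_B$.
\end{lem}

\begin{proof}
Let $w(A')$ be the displayed product at a point $A'$ near $A$, viewed as a form of degree $l(B)$. Let $G$ be the space of forms of degree $n-1-l(B)$, and let $X_B$ be an affine subspace of $X$ through $A$ complementary to $w(A)G$. The map
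\[
X_B\times G\to X,\qquad(A',u)\mapsto A'+w(A')u,
\]
is \'etale at $(A,0)$. Let $\pi_B$ be the first projection in these coordinates. Adding $w(A')u$ does not change $t$, and it changes $D_j$ by a multiple of $w(A')$. By the uniqueness in Hensel's lemma it does not change $W_{z,j}$. On $X_0$ the part of $\dv A'$ near $B$ divides $w(A')$, so the same argument applies to it.
\end{proof}

Let $B_1,B_2,\dots$ be disjoint, with $\sum l(B_i)\le n$. By the Chinese remainder theorem, the map from $X$ to the fibre product of the $X_{B_i}$ over the $t$--line is smooth at $A$. The K\"unneth formulae for direct images and for nearby cycles \cite[4.7]{I} give
\begin{equation}\label{kun}
\Psi\Big(\bigotimes_i\cL_{B_i}\Big)=\bigotimes_i\Psi(\cL_{B_i}),
\end{equation}
and the right side is a smooth pull--back of an exterior product.

\subsection{Proof of the Vanishing Theorem}
Put $c_0=(k+1)\nu(5\nu+\kappa+4)$ and $\Psi=\Psi(\cL)$.

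\smallskip
\emph{Step 1. Reduction to a stalk.}
On $\mathbb G_m\times U$ the sheaf $\cL$ is pulled back from $U$, up to a quadratic character of $t$. We remove that character, which does not affect $\Psi$. The derived direct image of $\cL$ on $X$ is then equivariant for scaling, so its stalk at $0$ is
\[
R\Gamma(\mathbb G_m,\overline{\mathbb Q}_\ell)\otimes R\Gamma(U,\cL).
\]
This stalk is also the cohomology of the inertia group at $t=0$ with coefficients in $\Psi_0$. It therefore suffices to prove that $\Psi$ is $d$--acyclic at $0$.

Let $X^\circ\subset X_0$ be the open set of non--zero forms with at least $n-d-2$ distinct roots outside $S$. Its complement has dimension at most $n-d-2$. By (D1) we may replace $\Psi$ by the derived direct image of $\Psi|_{X^\circ}$. For $A\in X^\circ$, the roots which are multiple or lie in $S$ have total multiplicity at most $2d+2$.

\smallskip
\emph{Step 2. Marking roots.}
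From now on ``double root'' means a root outside $S$ of multiplicity exactly two. Let $Z_1(A)$ be the part of $\dv A$ supported on $S$ and on the roots of multiplicity at least three. Let $\iota_a:X_{(a)}\to X^\circ$ be the locus $\deg Z_1(A)=a$. Then $\Psi|_{X^\circ}$ is a successive extension of the complexes
\[
R\iota_{a*}\cP[-e],\qquad\cP={}^p\cH^e(\iota_a^!\Psi),\quad e\ge n.
\]

Let $A\in X_{(a)}$, and let $B$ be the union of $S$ and the support of $Z_1(A)$. By \eqref{Lsplit}, \eqref{kun} and Lemma \ref{tame}, near $A$ we have
\begin{equation}\label{loc}
\Psi=\bigoplus\Psi(\cL_B)\otimes\bigotimes_z\Psi_z,\qquad \cP=\bigoplus\cP_B\otimes\bigotimes_z\Psi_z.
\end{equation}
Here $z$ runs over the double roots and $\Psi_z=\Psi(\cL_z)$. In the second formula $\cP_B$ is a perverse sheaf in the $B$--variables; that formula holds because $X_{(a)}$ is defined by a condition on those variables alone. We suppress the shifts which make the factors perverse.

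Let $H_z$ be the divisor on which the root near $z$ remains double, and put $\cS_z=\cH^0\Psi_z$. Lemma \ref{tame} gives an exact sequence of perverse sheaves
\[
0\to\cS_z\to\Psi_z\to\Phi_z\to0,
\]
with $\Phi_z$ supported on $H_z$. The sheaf $\cS_z$ is lisse along $H_z$ and has no sections supported there. So it is a perverse quotient of the extension by zero from the complement of $H_z$. In particular, an exterior product containing the factor $\cS_z$ has no non--zero quotient supported on $H_z$.

Let $\cP_s$ be the smallest perverse subsheaf of $\cP$ such that $\cP/\cP_s$ is supported on forms with more than $s$ double roots, and let $\cP_{-1}=0$. By the previous paragraph, locally
\[
\cP_s=\bigoplus\ \sum_{|I|\le s}\cP_B\otimes\bigotimes_{z\in I}\Psi_z\otimes\bigotimes_{z\notin I}\cS_z.
\]
So $\cP_s/\cP_{s-1}$ is locally the direct sum, over the sets $I$ of $s$ double roots, of
\begin{equation}\label{piece}
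\bigoplus\cP_B\otimes\bigotimes_{z\in I}\Phi_z\otimes\bigotimes_{z\notin I}\cS_z.
\end{equation}

Put $b=a+2s$. Only $b\le2d+2$ can occur. Let
\[
\cV_b=\{(Z,A):Z\text{ an effective divisor of degree }b,\ A\in X_0\text{ vanishing on }Z\}.
\]
This is a vector bundle over $\PP^b$, of total dimension $n$, and it is proper over $X_0$. Let $\iota:X_{(a,s)}\to\cV_b$ be the locus where $A\in X_{(a)}$ and $Z=Z_1(A)+2\sum_{z\in I}z$ for a set $I$ of $s$ double roots. The projection $\rho:X_{(a,s)}\to X_{(a)}$ is finite and unramified, and its branches are indexed by $I$.

Let $\cQ$ be the smallest perverse subsheaf of ${}^p\cH^0\rho^!(\cP/\cP_{s-1})$ whose quotient is supported on forms with more than $s$ double roots. On the branch $I$ it equals \eqref{piece}. Hence $\rho_*\cQ=\cP_s/\cP_{s-1}$. Put
\[
\cG=R\iota_*\cQ[-e],
\]
a complex of depth at least $n$ on $\cV_b$. By proper base change, it now suffices to prove that each such $\cG$ is $d$--acyclic at every point $(Z,0)$.

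\smallskip
\emph{Step 3. Bringing most roots together.}
Fix $Z$, and use the same letter for a form defining it. Choose a point $z_0$ outside $S$ and $Z$. Choose a square--free form $J$ of degree $5\nu d$ whose roots avoid $S$, $Z$ and $z_0$. In the fibre of $\cV_b$ over $Z$ consider the linear space
\[
\Pi=\{Z\,(T-z_0)^mJu:\ u\text{ a form of degree }d\},\qquad m=n-1-b-(5\nu+1)d.
\]
It has dimension $d+1$, so $\cG|_\Pi$ has depth at least $d+1$. By (D2) it suffices to prove that $\cG$ is $d$--acyclic at $(Z,A)$ for every non--zero $A\in\Pi$.

Let $m'\ge m$ be the multiplicity of $z_0$ in $A$, and let $W$ be the local factor there. Now let $B$ consist of $S$ and the roots of $Zu$ other than $z_0$. The remaining roots of $A$ are simple, and there is at least one. The multiplicity of $A$ on $B$ is at most $b+2d\le4d+2$. So $l(B)\le5\nu d$ if $d_0$ is large, and $m'+l(B)\le n$. By Lemma \ref{sep} the map $(W,\pi_B)$ is smooth on $X_0$ at $A$. Near $(Z,A)$, and over $X^\circ$, the locus $X_{(a,s)}$ is defined by two independent conditions: $W$ is cube--free, and $Z$ is formed from the roots near $B$ as in Step 2.

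The simple roots contribute constant factors by Lemma \ref{tame}, so we may write $\cL=\bigoplus\cL_{z_0}\otimes\cL_B$ near $A$. Where $W$ is cube--free, the same lemma and the cup product give a map
\begin{equation}\label{cup}
\bigoplus W^*\cS\otimes\Psi(\cL_B)\longrightarrow\Psi.
\end{equation}
The construction of $\cQ$ is functorial, and \eqref{cup} induces an isomorphism on it near $(Z,A)$. Indeed, at a point of $X^\circ$ the left side is obtained from \eqref{loc} by replacing $\Psi_z$ with $\cS_z$ for the double roots near $z_0$. None of these roots belongs to $I$, so \eqref{piece} is unchanged.

By \eqref{factor} and Lemma \ref{comp}, the sheaf $\cS$ is locally a sum of exterior products of sheaves of the type $\cS_z$. So $\cS[m']$ is perverse on the cube--free locus, and is a quotient of the extension by zero from the square--free locus. It follows that, on the left side of \eqref{cup}, all the operations defining $\cQ$ act on the second factor only. Thus, over $X^\circ$, the complex $\cG$ agrees with
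\[
\cG'=\bigoplus W^*R\jmath_*\cS\otimes\cG_B.
\]
Here $\jmath$ is the inclusion of the cube--free locus, and $\cG_B$ is obtained from $\Psi(\cL_B)$ by performing Step 2 in the $B$--variables. All we need to know about $\cG_B$ is that it has depth at least $n$, and so has no cohomology in negative degrees.

The complex $\cG'$ also has depth at least $n$, and $\cG$ is the derived direct image of its restriction over $X^\circ$. The map $\cV_b\to X_0$ is quasi--finite near $(Z,A)$, so (D1) shows that $\cG$ and $\cG'$ have the same cohomology there in degrees at most $d$.

By Lemma \ref{comp} and scaling, the stalk of $R\jmath_*\cS$ at $(T-z_0)^{m'}$ is $R\Gamma(\cC_{m'},\cS(\bM))$. Here $M_j$ is a summand of the restriction of $V_{\lambda_j}\otimes\bigwedge^{i_j}\mathsf P$ to $\Br_{\nu_jm'}$. Suppose this stalk had cohomology in a degree at most $d$. Then Proposition \ref{top} and Lemma \ref{inv} would give, for every $j$,
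\[
|\lambda_j|+i_j\le(k+1)\big(\nu_jn+\deg f_j+1-\nu_j(m-\kappa d-2)\big)\le c_0d,
\]
provided $d_0$ is large. This contradicts the hypothesis. So $\cG'$, and with it $\cG$, is $d$--acyclic at $(Z,A)$. \qed

\section{The Moments}

In this section $C$ denotes constants depending only on $k$ and $\nu$, and $q$ is large in terms of $k$ and $\nu$. Constants implied by $\ll$ and $O$ in estimates may also depend on $q$ and the $F_j$. We put $w=\lfloor n/8\nu\rfloor$ and $D_j=F_j(A)$.

\subsection{Preparation for the Proof}
Let $\spc_\lambda$ denote a symplectic character and $s_\mu$ a Schur polynomial. For $\Theta\in\mathrm{USp}(2g)$ and $x=(x_1,\dots,x_k)$, the dual Cauchy identity \cite{BG} states that
\begin{equation}\label{cauchy}
\prod_ix_i^{-g}\det(1-x_i\Theta)=\sum_{\lambda\subset(k^g)}(-1)^{|\lambda|}\spc_\lambda(\Theta)\spc_{\tilde\lambda}(x),
\end{equation}
where $\tilde\lambda=(g-\lambda'_k,\dots,g-\lambda_1')$. Littlewood's identity \cite{KT} gives, modulo terms of degree greater than $g$,
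\begin{equation}\label{little}
\prod_{i\le i'}(1-x_ix_{i'})\prod_i\det(1-x_i\Theta)\equiv\sum_{\lambda\subset(k^g)}(-1)^{|\lambda|}\spc_\lambda(\Theta)s_{\lambda'}(x).
\end{equation}
Weyl's character formula, with its terms grouped by sign changes, reads $\spc_{\tilde\lambda}=\cW s_{\lambda'}$. Finally $\omega_D(y)=\sum_i(-y)^i\tr\bigwedge^i\sigma_D$, where $\sigma_D$ is Frobenius acting on the standard representation attached to the roots of $D$.

Put
\[
G_A(\bx,\by)=\Delta(\bx)\prod_j\omega_{D_j}(y_j)\prod_i\det(1-x_{ji}\Theta_{D_j}),
\]
and let $G^{\le w}$ denote the part of a power series $G$ of total degree at most $w$. Since $w\le g_j$, these identities show that the sum in Theorem \ref{thm1} equals
\begin{equation}\label{decomp}
\sum_{A\in U(\fq)}\cW G_A^{\le w}\ +\sum_{\sum_j(|\lambda_j|+i_j)>w}\pm\,\Sigma(\boldsymbol\lambda,\mathbf i)\prod_jy_j^{i_j}\spc_{\tilde\lambda_j}(x_{j1},\dots,x_{jk_j}),
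\end{equation}
where
\[
\Sigma(\boldsymbol\lambda,\mathbf i)=\sum_{A\in U(\fq)}\prod_j\spc_{\lambda_j}(\Theta_{D_j})\tr{\textstyle\bigwedge^{i_j}}\sigma_{D_j}.
\]

We also need a bound for $\cW$. For every partition $\mu$, the function $\cW s_\mu$ is zero or, up to sign, a symplectic character of dimension $\ll(n+|\mu|)^C$. Let $G$ be symmetric in each group of $x$--variables and holomorphic on the closed polydisc of radius $2$. Its Schur coefficients are $\ll2^{-|\mu|}\sup|G|$, by Cauchy's estimate applied to $G$ times the Vandermonde determinants. So $\cW G$ is regular for $|x_{ji}|=1$, $|y_j|\le1$, and there
\begin{equation}\label{Wbound}
\cW G\ll n^C\sup|G|.
\end{equation}

\subsection{The Main Term}

\begin{lem}\label{euler}
The function $\cA$ is holomorphic for $|x_{ji}|,|y_j|\le q^{1/8}$.
\end{lem}

\begin{proof}
Each $E_Q$ is holomorphic there. Let $Q$ have degree $e$ and no root in $S$. Put $\xi_{ji}=x_{ji}^e|Q|^{-1/2}$, so that $|\xi_{ji}|\le|Q|^{-3/8}$. Let $\rho_j$ be the number of roots of $F_j$ modulo $Q$, and let $a_j=\sum_{a\bmod Q}\leg{F_j(a)}Q$. By Weil's bound, $a_j$ and the corresponding sums for $F_jF_{j'}$ with $j\ne j'$ are $O(|Q|^{1/2})$. Hence
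\begin{equation}\label{EQ}
E_Q=1-\sum_j\frac{\rho_jy_j^e}{|Q|}+\sum_{j,i}\frac{a_j\xi_{ji}}{|Q|}+\sum_j\sum_{i\le i'}\xi_{ji}\xi_{ji'}+O(|Q|^{-9/8}).
\end{equation}
Over $T\notin S$, let $\zeta_j(u)$ be the zeta function of the curve $F_j(T,Y)=0$. Let $L_j(u)$ be the $L$--function of the quadratic character of $F_j$ on the $(T,Y)$--plane, again over $T\notin S$. Comparing Euler factors gives
\begin{equation}\label{Afac}
\cA=\cA_0\prod_j\frac{\prod_iL_j(q^{-3/2}x_{ji})}{(1-y_j)\,\zeta_j(y_j/q)},
\end{equation}
where $\cA_0$ is an Euler product converging absolutely around the polydisc. The function $\zeta_j$ has a pole at $1/q$ and no zero with $|u|<q^{-1/2}$. The poles of $L_j$ come from $H^2_c$, so they satisfy $|u|\ge1/q$ by \cite{D2}.
\end{proof}

\begin{remark}\label{nonzero}
By \eqref{Afac}, $\cA(\one,\one)\ne0$ if and only if each $F_j$ is irreducible over $\fq(T)$, no prime divides all values of $F$, and $L_j(q^{-3/2})\ne0$ whenever $k_j>0$. The last condition holds if $\nu_j\le2$, since then $a_j=O(1)$. It also holds for $Y^\nu+T$ with $\nu$ odd and prime to $q$, since then $L_j=1$.
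\end{remark}

\begin{prop}\label{main}
We have
\[
\sum_{A\in U(\fq)}\cW G_A^{\le w}=q^n\cW\cA+O\big(C^nq^{n-w/8}\big).
\]
\end{prop}

\begin{proof}
Expand the $L$--functions, and write $(1-y)\omega_D(y)=\sum_{a\mid D}\mu(a)y^{\deg a}$. Each coefficient of $G_A^{\le w}$ becomes a sum of $\ll C^nq^w$ functions $\phi(A)$. Each $\phi$ is bounded by $1$ and periodic modulo a polynomial of degree at most $w$. The matching coefficient of $\cA$ is the sum of the means of $\phi\prod_j\mu^2(D_j)$, for $A$ uniformly distributed in $\prod_Q\fq[T]/Q^2$.

In both averages replace $\mu^2(D_j)$ by the sum of $\mu(h)$ over monic $h$ with $h^2\mid D_j$ and $\deg h\le2w$. Every resulting term has a period of degree at most $w+4rw\le n$. So its mean over $\cM_n$ equals its mean in the product space. It remains to bound the two errors.

For square--free $h$, the polynomial $F$ has $\ll\nu^{\deg h}$ roots modulo $h^2$. So the error in the product space is
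\[
\ll\sum_{\deg h>2w}(2^r\nu)^{\deg h}|h|^{-2}\ll C^nq^{-2w}.
\]
In $\cM_n$ the error at each $A$ is at most $C^n$. It vanishes unless $F(A)=h^2h_1$ over $\Fb$, with $h$ monic of degree $2w$. Given $h$, Hensel's lemma determines $A$, up to finitely many choices, modulo a divisor of $h^2$ of degree $4w-O(1)$. So the variety of such triples $(A,h,h_1)$ has dimension at most $n-2w+O(1)$. By B\'ezout's theorem its components have total degree at most $C^n$. The same bounds hold for the closure of its projection to $A$, which therefore has $\ll C^nq^{n-2w}$ rational points.

Thus each coefficient of $\sum_AG_A^{\le w}-q^n\cA^{\le w}$ is $\ll C^nq^{n-w}$. By Lemma \ref{euler}, $\cA-\cA^{\le w}\ll(2q^{-1/8})^w$ on the polydisc of radius $2$. Now apply \eqref{Wbound}.
\end{proof}

\subsection{Contributions of Large Representations}

\begin{prop}\label{err}
If $\sum_j(|\lambda_j|+i_j)>w$, then $\Sigma(\boldsymbol\lambda,\mathbf i)\ll C^nq^{n-w/(2c_0\nu)}$.
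\end{prop}

\begin{proof}
Let $\Sigma_m$ be the same sum over $\mathbb F_{q^m}$. Its summand is the trace function of a sheaf of weight zero, which is geometrically a self--dual direct summand of $\cL$. Theorem \ref{van} applies with $d=\lfloor w/(c_0\nu)\rfloor$. By Poincar\'e duality the compactly supported cohomology vanishes in degrees at least $2n-d$. The trace formula and Deligne's theorem \cite{D2} give
\[
\Sigma_m=\sum_\alpha n_\alpha\alpha^m,\qquad n_\alpha\in\mathbb Z,\quad0<|\alpha|\le q^{n-(d+1)/2},
\]
with the $\alpha$ distinct. Such an expression is determined by the sequence $(\Sigma_m)$. So it suffices to show, using any formula for $\Sigma_m$, that $\sum|n_\alpha|\le C^n$.

By the dual Jacobi--Trudi formula \cite{KT}, $\spc_\lambda(\Theta_D)$ is a signed sum of at most $C$ products of $k$ coefficients $q^{-e/2}\sum_{f\in\cM_e}\leg Df$, with $e<\deg D$. Also
\[
\tr{\textstyle\bigwedge^i}\sigma_D=(-1)^i\sum_{a\mid D,\ \deg a\le i}\mu(a),
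\]
and $\mu(a)=\pm\leg{a'}a$ by Pellet's formula. Let $\psi$ be a non--trivial additive character, with quadratic Gauss sum $\gamma$. For $f\in\cM_e$ prime to $D$,
\[
\leg Df=\pm\gamma^{-e}\sum_{u\bmod f}\psi\big(\text{coefficient of }T^{e-1}\text{ in }Du^2\bmod f\big),
\]
because this quadratic form in $u$ has determinant $\pm\operatorname{Res}(f,D)$. The signs depend only on the degrees and the field. Over $\mathbb F_{q^m}$ all the normalizing factors have the form $\pm\beta^m$.

Introduce the coefficients of the $D_j$, and of all quotients and remainders, as new variables. Impose each coprimality condition, including $(D_j,D_j')=1$, by introducing the unique modular inverse. Then $\Sigma_m$ becomes a sum of at most $n^C$ terms. Each is $\pm\beta^m$ times an additive character sum, with linear phase, over an affine variety defined by at most $Cn$ equations of degree at most $\nu+3$ in at most $Cn$ variables. By Katz's bound \cite[Theorem 12]{K}, the total Betti number of such a sum is at most $C^n$.
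\end{proof}

\subsection{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
The second sum in \eqref{decomp} has $\ll n^C$ terms, and the characters $\spc_{\tilde\lambda_j}$ are $\ll n^C$ on the unit torus. Propositions \ref{main} and \ref{err} show that \eqref{decomp} equals
\[
q^n\cW\cA+O\big(C^nq^{(1-2\delta)n}\big),\qquad\delta=\frac1{32c_0\nu^2}.
\]
Choose $q_0$ large enough that $q_0^\delta\ge C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $\bx=\one$ and $\by=\one$ in Theorem \ref{thm1}. Expand
\[
\cA(\bx,\one)=\sum_{\boldsymbol\mu}b_{\boldsymbol\mu}\prod_js_{\mu_j}(x_{j1},\dots,x_{jk_j}).
\]
The coefficients are independent of $n$ and decay exponentially. By Weyl's dimension formula, $\cW s_{\mu_j}(\one)$ is a polynomial in $g_j$ and $\mu_j$. Its leading term in $g_j$ is
\[
s_{\mu_j}(\one)\prod_{1\le i\le i'\le k_j}\frac{2g_j}{i+i'}=s_{\mu_j}(\one)\,c_{k_j}(2g_j)^{k_j(k_j+1)/2}.
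\]
Since $2g_j=\nu_jn+\deg f_j-1$, summing over $\boldsymbol\mu$ shows that $\mathcal R(n)=\cW\cA(\one,\one)$ is a polynomial of degree at most $K$, with the stated coefficient of $n^K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} J. C. Andrade, H. Jung and A. Shamesaldeen, \emph{The integral moments and ratios of quadratic Dirichlet $L$--functions over monic irreducible polynomials in $\mathbb F_q[T]$}, arXiv:1807.06347.

\bibitem{AK} J. C. Andrade and J. P. Keating, \emph{Mean value theorems for $L$--functions over prime polynomials for the rational function field}, Acta Arith. 161 (2013); arXiv:1401.0418.

\bibitem{Ba} J. Backelin, \emph{On the rates of growth of the homologies of Veronese subrings}, Lecture Notes in Math. 1183, Springer, 1986.

\bibitem{BP} S. Baluyot and K. Pratt, \emph{Dirichlet $L$--functions of quadratic characters of prime conductor at the central point}, J. Eur. Math. Soc. 24 (2022).

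\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$--functions}, arXiv:2302.07664.

\bibitem{BF} H. M. Bui and A. Florea, \emph{Moments of Dirichlet $L$--functions with prime conductors over function fields}, arXiv:1909.00854.

\bibitem{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$--functions}, Proc. London Math. Soc. 91 (2005).

\bibitem{D1} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem{D2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

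\bibitem{SGA7} P. Deligne and N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, Springer, 1973.

\bibitem{ERT} D. Eisenbud, A. Reeves and B. Totaro, \emph{Initial ideals, Veronese subrings, and rates of algebras}, Adv. Math. 109 (1994).

\bibitem{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

\bibitem{ETW} J. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{EVW} J. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\bibitem{E} A. Entin, \emph{On the Bateman--Horn conjecture for polynomials over large finite fields}, Compos. Math. 152 (2016).

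\bibitem{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).

\bibitem{GV} D. Goldfeld and C. Viola, \emph{Mean values of $L$--functions associated to elliptic, Fermat and other curves at the centre of the critical strip}, J. Number Theory 11 (1979).

\bibitem{I} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem{J} M. Jutila, \emph{On the mean value of $L(\frac12,\chi)$ for real characters}, Analysis 1 (1981).

\bibitem{K} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$--functions at $s=1/2$}, Comm. Math. Phys. 214 (2000).

\bibitem{KT} K. Koike and I. Terada, \emph{Young--diagrammatic methods for the representation theory of the classical groups of type $B_n$, $C_n$, $D_n$}, J. Algebra 107 (1987).

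\bibitem{Li} J. Li, \emph{The second moment of quadratic Dirichlet $L$--functions of prime conductor}, arXiv:2612.25932.

\bibitem{Ma} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$}, arXiv:2606.26440.

\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{Sa1} W. Sawin, \emph{A representation theory approach to integral moments of $L$--functions over function fields}, Algebra Number Theory 14 (2020).

\bibitem{Sa2} W. Sawin, \emph{Square--root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).

\bibitem{SS1} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\mathbb F_q[T]$}, Ann. of Math. 196 (2022).

\bibitem{SS2} W. Sawin and M. Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, Invent. Math. 229 (2022).

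\bibitem{ShS} Q. Shen and J. Stucky, \emph{The fourth moment of quadratic Dirichlet $L$--functions II}, arXiv:2402.01497.

\bibitem{S} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$--functions at $s=\frac12$}, Ann. of Math. 152 (2000).

\end{thebibliography}

\end{document}
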